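\documentclass[11pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\T}{\intercal}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\mcl}{\mathcal}
\newcommand{\msf}{\mathsf}
\newcommand{\td}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
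\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title[Nonlinear interactions in mean-field spin glasses]{Nonlinear interactions in mean-field spin glasses, and the universality of quiet planting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the limit free energy of mean-field spin glasses whose energy is an arbitrary continuous function of the joint empirical law of the spins and their local fields. The spins may be vector-valued and of several species, the coupling matrix is any orthogonally invariant matrix without outliers, and no convexity is assumed. The limit is a supremum over planted models, each of which is evaluated by a finite-dimensional replica-symmetric formula. The reason is that every empirical law that occurs can be planted at an arbitrarily small entropy cost per site, provided that finitely many auxiliary vectors are planted along with the spins.
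\end{abstract}

\maketitle

\section{Introduction}

Let $O$ be a Haar-distributed $N$-by-$N$ orthogonal matrix, let $\Lambda$ be a deterministic diagonal matrix with entries $\lambda_1,\dots,\lambda_N$, and set $J:=O^\T\Lambda O$. Each site $i\le N$ has a fixed species $\ell_i$ in a finite set $\msf L\subset\R$, and a spin $\si_i$ in a finite set $S_{\ell_i}\subset\R^D$. We regard a configuration $\si$ as an $N$-by-$D$ matrix. The local field at site $i$ is the row $(J\si)_i$, and the \emph{profile} of $\si$ is
\[
L_N(\si):=\frac1N\sum_{i=1}^N\de_{(\ell_i,\,\si_i,\,(J\si)_i)}\in\mcl P_1 .
\]
Here $\mcl P_1$ is the space of probability measures on $\R^{1+2D}$ with a finite first moment, equipped with the Wasserstein distance $\msf W_1$. For any continuous $\Theta:\mcl P_1\to\R$, we will compute the limit of
\begin{equation}\label{e.F}
F_N:=\frac1N\log Z_N,\qquad Z_N:=\sum_\si\exp\big(N\Theta(L_N(\si))\big).
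\end{equation}
We assume that the empirical law of $(\ell_i)$ converges to a measure $\nu_1$ with support $\msf L$, that the empirical law of $(\lambda_i)$ converges to a compactly supported measure $\nu_2$, and that $\max_i\operatorname{dist}(\lambda_i,\operatorname{supp}\nu_2)\to0$.

When $\Theta$ is linear, the energy takes the form
\begin{equation}\label{e.phi}
\sum_{i=1}^N\phi\big(\ell_i,\si_i,(J\si)_i\big),
\end{equation}
with $\phi$ any continuous function of at most linear growth. By conditioning on the eigenvalues, we can take for $J$ a GOE or a Wishart matrix. If different species have their spins in orthogonal subspaces of $\R^D$, then the local field records the contribution of each species separately, so the energy may involve any block of $J$ together with its transpose. The bipartite model of \cite{M}, with finitely many spin values, is the case of two species, a GOE matrix, and a function $\phi$ that is affine in the field.

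Some definitions are needed to state the result. A \emph{source} in dimension $r$ is a pair $(a,x)$, where $a$ is a random variable called the \emph{label}, and
\begin{equation}\label{e.source}
x=\rho\,x^\circ+\sqrt{1-\rho^2}\,\xi\in\R^r .
\end{equation}
Here $\rho\in(0,1)$, the vector $x^\circ$ takes finitely many values, $\E[x^\circ x^{\circ\T}]=I$, and $\xi$ is a standard Gaussian vector independent of $(a,x^\circ)$. For a positive semidefinite matrix $\Ga$ and an independent standard Gaussian vector $g$, put $z=\Ga x+\Ga^{1/2}g$. We write $\mcl I(\Ga)$ for the mutual information between $x$ and $z$ given $a$, and $\mcl E(\Ga):=\E\Cov(x\,|\,a,z)$.

Given two sources $(a_1,x_1)$ and $(a_2,x_2)$ with the same $r$ and $\rho$, we set
\begin{align}
\label{e.Phi}
\Phi(\Ga_1,\Ga_2)&:=\tfrac12\log\det(I+\Ga_1+\Ga_2)-\mcl I_1(\Ga_1)-\mcl I_2(\Ga_2),\\
\label{e.K}
K&:=\max\big\{\Phi(\Ga_1,\Ga_2)\ :\ \mcl E_1(\Ga_1)=\mcl E_2(\Ga_2)=(I+\Ga_1+\Ga_2)^{-1}\big\}.
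\end{align}
Thus $K$ is the largest critical value of a function defined by $r$-dimensional Gaussian integrals. We will see that it is well defined and nonnegative.

An \emph{$\ep$-planting} $\pi$ consists of such a pair of sources, in any dimension $r$, and of two matrices $A,B\in\R^{D\times r}$. The labels must be of the form $a_1=(\ell,\si)$ and $a_2=\lambda$, with $\ell\sim\nu_1$, $\si\in S_\ell$ and $\lambda\sim\nu_2$, and we require that
\begin{equation}\label{e.planting}
\E|\si-Ax_1|^2+\E|Bx_2-\lambda Ax_2|^2\le\ep^2 .
\end{equation}
The profile $\mu_\pi$ of the planting is the law of $(\ell,\si,Bx_1)$. We denote by $H(\pi)$ the conditional Shannon entropy of $\si$ given $\ell$, by $K^\si(\pi)$ the quantity \eqref{e.K}, and by $K(\pi)$ the same quantity computed with the label $\ell$ in place of $(\ell,\si)$. Finally, with $\sup\emptyset=-\infty$,
\begin{equation}\label{e.s}
s(\mu):=\lim_{\ep\to0}\ \sup\big\{H(\pi)-K^\si(\pi)\ :\ \pi\text{ an $\ep$-planting},\ K(\pi)\le\ep,\ \msf W_1(\mu_\pi,\mu)\le\ep\big\}.
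\end{equation}

\begin{theorem}\label{t.main}
For every continuous $\Theta:\mcl P_1\to\R$, we have, almost surely and in $L^1$,
\[
\lim_{N\to\infty}F_N=\sup_{\mu\in\mcl P_1}\big\{\Theta(\mu)+s(\mu)\big\}.
\]
\end{theorem}

To read the formula, sample two $N$-by-$r$ matrices $X_1$ and $X_2$ with independent rows distributed as $x_1$ and $x_2$, and then choose $O$ uniformly subject to $OX_1\simeq X_2$. The condition \eqref{e.planting} says that $\si\simeq X_1A^\T$ and $J\si\simeq X_1B^\T$, so the planted matrix has a configuration with profile close to $\mu_\pi$. The number $NK$ is the replica-symmetric prediction for the relative entropy of $O$ with respect to the Haar measure, given the labels. For instance, if $r=1$ and $x_1^\circ=x_2^\circ=1$, then $K=-\frac12\log(1-\rho^4)$, which is the cost of forcing one entry of $O$ to equal $\rho^2$. The condition $K(\pi)\simeq0$ thus says that the planting is \emph{quiet}: it hardly changes the law of the disorder. The term $K^\si(\pi)$ is then the information that the matrix carries about the spins.

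\begin{corollary}\label{c.main}
Let $\mu\in\mcl P_1$, and let $\mcl N_N(\de)$ be the number of configurations $\si$ such that $\msf W_1(L_N(\si),\mu)\le\de$. Almost surely,
\[
\lim_{\de\to0}\liminf_{N\to\infty}\frac1N\log\mcl N_N(\de)=\lim_{\de\to0}\limsup_{N\to\infty}\frac1N\log\mcl N_N(\de)=s(\mu).
\]
Moreover, $\mu$ is almost surely a limit of profiles of configurations if and only if there are $\ep$-plantings $\pi_\ep$ such that $\mu_{\pi_\ep}\to\mu$ and $K(\pi_\ep)\to0$ as $\ep\to0$.
\end{corollary}

Planting the spins alone is quiet only as long as the quenched and annealed free energies agree. The corollary says that this limitation disappears once auxiliary vectors are planted too. This holds for ground states as well, and whatever the number of steps of replica symmetry breaking.

It is helpful to sort models by the way in which the disorder enters the energy. In the first group the energy is a Gaussian process. This is the setting of \cite{M}, where the difficulty was the nonconvexity of the covariance. In the second group, that of perceptrons, the energy is a nonlinear function of the fields that one layer of spins exerts on a separate set of sites. In both groups the limit is now known, as recalled below.

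In the third group, the same matrix acts nonlinearly in both directions. This is the case for \eqref{e.phi} with a general $\phi$. Examples are the counting of states of the Sherrington--Kirkpatrick model in which the spins are aligned with their local fields, and networks with tied weights, such as $\tau\simeq\operatorname{sign}(W\si)$ and $\si\simeq\operatorname{sign}(W^\T\tau)$. Here $\log Z_N$ is not a convex function of the disorder, so the log-concavity argument of \cite{Ho,CHI} is not available. We know of no earlier formula for the limit in this group that is valid at all temperatures, even for $\pm1$ spins and a GOE matrix. The same goes for multi-species or vector spins with general orthogonally invariant couplings. Theorem~\ref{t.main} covers all these models, with hard constraints understood up to a vanishing tolerance as in Corollary~\ref{c.main}. It has two limitations: it concerns matrices rather than higher-order tensors, and where a Parisi formula is known, that formula is more explicit than \eqref{e.s}.

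Here is why the theorem holds. The lower bound amounts to showing that the relative entropy of a planted matrix is at most $NK$. This is a problem of Bayesian inference, and a replica-symmetric cavity computation suffices.

For the upper bound, we sample $\si$ from the Gibbs measure. Given $\si$, the matrix $O$ has relative entropy $O(N)$. We reveal $O$ one vector at a time, looking for directions in which it is atypical. After a bounded number of steps, no bounded number of further queries uncovers more than $\de N$ of relative entropy. The vectors revealed so far define our planting. Suppose that it is not quiet. Then a message-passing iteration, run in the planted model and started from the planted vectors, finds a solution to a system of TAP equations which a Haar matrix possesses with probability at most $e^{-NK}$. But this iteration makes a bounded number of queries, so it can also be run on the true matrix $O$, which is a contradiction. The delicate point is that $r$ depends on $\de$, so the last step must tolerate errors that are not small in terms of $r$. We correct these errors one query at a time, and charge the corrections to auxiliary Gaussian matrices at a cost that does not depend on $r$.

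We turn to earlier work. The Parisi formula was proved in \cite{Gue,Tal,Pan}. For nonconvex Gaussian models, a Hamilton--Jacobi description of the limit was conjectured in \cite{M}, where one bound was proved. The limit was then identified for multi-species models with Ising or spherical spins in \cite{CIM,BM,CMsph}. For vector spins, its existence was shown in \cite{Ho}, and it was expressed in \cite{CHI} through Hamilton--Jacobi equations with a constraint on the empirical law of the spins. Perceptrons are treated in \cite{OAperc,CMperc} and in the works discussed in \cite{CMperc}, the Hopfield model in \cite{Hop}, and the quadratic Ising model with orthogonally invariant couplings in \cite{OAorth}. The counting of locally stable states goes back to \cite{BrM}; see \cite{MSS,MW} for rigorous results by moment methods. None of these results is used below, and neither is ultrametricity.

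Quiet planting was introduced in \cite{AC,KZ}, and its threshold was related to a replica-symmetric functional in \cite{CKPZ}. Second-moment conditions for the occurrence of a profile in a random regular graph are given in \cite{BBS}, and second moments are iterated in \cite{HS} to reach the spherical Parisi formula. The functional \eqref{e.Phi} is of the type proposed in \cite{OW,Ree}, and the iteration is a variant of those in \cite{Bol,MP,RSF}. We also borrow the cavity scheme of \cite{ASS}, the use of side information from \cite{Mon}, the projection between orthogonal groups from \cite{Ner}, the counting of TAP solutions from \cite{FMM}, the entropy-increment argument from \cite{Tao}, and the sequential coupling from \cite{TalT2}.

Section~\ref{s.defs} studies the functional $\Phi$ and states a stronger form of Theorem~\ref{t.main}. Section~\ref{s.planted} bounds the relative entropy of a planted model and deduces the lower bound. Section~\ref{s.tap} constructs and counts TAP solutions. Section~\ref{s.every} approximates an arbitrary model by planted ones, and completes the proof. Section~\ref{s.open} raises some questions, and the appendix contains three Gaussian lemmas.

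\section{Definitions and basic properties}\label{s.defs}

We write $|\cdot|$ for the Euclidean and Hilbert--Schmidt norms, and $\|X\|:=N^{-1/2}|X|$. A \emph{frame} is a matrix $X\in\R^{N\times r}$ such that $X^\T X=NI$. Functions act on matrices row by row, and the empirical law of a matrix is that of its rows. The index $b\in\{1,2\}$ is called the \emph{side}, and $\bar b:=3-b$. Symmetric matrices, and pairs of them, carry the positive semidefinite order.

We will consider orthogonal matrices $O$ with an arbitrary law. We write $\KL(O\,|\,Y)$ for the expected relative entropy, with respect to the Haar measure, of the law of $O$ given $Y$. If $Y'$ is discrete and $H$ denotes the Shannon entropy, then
\begin{equation}\label{e.chain}
\KL(O\,|\,Y,Y')=\KL(O\,|\,Y)+H(Y'\,|\,Y)-H(Y'\,|\,O,Y).
\end{equation}
Two classical inequalities will be used. On each component of the orthogonal group, an $L$-Lipschitz function $\varphi$ satisfies $\log\E e^{\varphi-\E\varphi}\le CL^2/N$, see \cite[Chapter~5]{Mec}; the same holds for matrices with independent $\mcl N(0,1/N)$ entries. Second, a random unit vector $u\in\R^n$ with relative entropy $h$ with respect to the uniform law can be coupled with a uniform unit vector $\td u$ so that
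\begin{equation}\label{e.T2}
\E|u-\td u|^2\le\frac{2h}{n-2},
\end{equation}
see \cite{OV}.

Given a source and $\Ga\ge0$, with $z=\Ga x+\Ga^{1/2}g$ as above, we define
\[
T(\Ga):=\mcl E(\Ga)^{-1}-I-\Ga,\qquad f(a,z):=\mcl E(\Ga)^{-1}\E[x\,|\,a,z]-z,
\]
and we write $\nabla f$ for the Jacobian matrix of $f$ in $z$.

\begin{lemma}\label{l.source}
We have $0\le T\le(1-\rho^2)^{-1}I$ and $\nabla\mcl I=\frac12\mcl E$. The derivative of $T$ in the direction $d$ is $\E[\nabla f\,d\,\nabla f^\T]$, so $T$ is increasing. The first and second derivatives of $f$ in $z$ are bounded, and
\begin{equation}\label{e.moments}
\E\nabla f=0,\qquad\E[fx^{\circ\T}]=\rho^{-1}T,\qquad\E[fz^\T]=T\Ga,\qquad\E[ff^\T]=T+T^2 .
\end{equation}
\end{lemma}

\begin{proof}
Revealing $x^\circ$ gives $\mcl E\ge((1-\rho^2)^{-1}I+\Ga)^{-1}$, and the best linear estimator gives $\mcl E\le(I+\Ga)^{-1}$. This is the bound on $T$.

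The law of $x$ given $(a,z)$ is its law given $a$, tilted by $\exp(z\cdot x-\frac12x\cdot\Ga x)$. It is a finite mixture of Gaussians with a common covariance and with means at bounded distance from one another. Its covariance $\msf C$ and its third cumulants are therefore bounded, and $\nabla f=\mcl E^{-1}\msf C-I$. The identities $\nabla\mcl I=\frac12\mcl E$ and $\mcl E'[d]=-\E[\msf Cd\msf C]$ are classical \cite{PP}, and the latter gives the derivative of $T$.

Since $\E\nabla f=0$, Gaussian integration by parts shows that $f$ is orthogonal to $g$ and to $\xi$. Moreover, $\E[fx^\T]=\mcl E^{-1}(I-\mcl E)-\Ga=T$. This gives the second and third identities in \eqref{e.moments}. Finally, $\E[ff^\T]=\E[fx^\T]\mcl E^{-1}-\E[fz^\T]=T(I+T)$.
\end{proof}

For a pair of sources and $\Ga=(\Ga_1,\Ga_2)$, we set $\mathbf T(\Ga):=(T_2(\Ga_2),T_1(\Ga_1))$. The constraint in \eqref{e.K} reads $\Ga=\mathbf T(\Ga)$, and it defines a compact set. The derivative of $\mathbf T$ at $\Ga$ is the order-preserving linear map
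\[
\mcl M_\Ga(d_1,d_2):=\big(\E[\nabla f_2\,d_2\nabla f_2^\T],\ \E[\nabla f_1\,d_1\nabla f_1^\T]\big).
\]

\begin{lemma}[Critical points]\label{l.crit}
If $\Ga\le\mathbf T(\Ga)$, then $\Phi(\Ga)\le K$. In particular, $K\ge0$. Moreover, the maximum in \eqref{e.K} is attained at some $\Ga$ for which the spectral radius of $\mcl M_\Ga$ is at most $1$.
\end{lemma}

\begin{proof}
For $t\in[0,1)$, let $\mathbf T^t:=\mathbf T+t(I,I)$, and define $\Phi^t$ by replacing $I$ with $(1-t)I$ in the determinant in \eqref{e.Phi}. Then
\[
2\nabla_{\Ga_1}\Phi^t=\big((1-t)I+\Ga_1+\Ga_2\big)^{-1}-\big(I+\Ga_1+T_1(\Ga_1)\big)^{-1},
\]
which is nonnegative when $\Ga_2\le T_1(\Ga_1)+tI$.

Suppose that $\Ga\le\mathbf T^t(\Ga)$, and increase $\Ga_1$ along a segment up to $T_2(\Ga_2)+tI$. Since $T_1$ is increasing, the inequality $\Ga\le\mathbf T^t(\Ga)$ is preserved along the way, and thus $\Phi^t$ does not decrease. We do the same with $\Ga_2$, and repeat. We obtain a bounded increasing sequence. Its limit $\Ga^t$ is a fixed point of $\mathbf T^t$, and $\Phi^t(\Ga^t)\ge\Phi^t(\Ga)$. For $t=0$ this proves the first claim, which applies to $\Ga=0$.

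Now start from a maximizer $\Ga$ of \eqref{e.K}. The map $t\mapsto\Ga^t$ is increasing, so it is differentiable at almost every $t$, and there $\dot\Ga^t=\mcl M_{\Ga^t}\dot\Ga^t+(I,I)$ with $\dot\Ga^t\ge0$. It follows that $\sum_j\mcl M_{\Ga^t}^j(I,I)\le\dot\Ga^t$, so the spectral radius of $\mcl M_{\Ga^t}$ is less than $1$. The limit of $\Ga^t$ as $t\downarrow0$ has the required properties.
\end{proof}

We will prove the following extension of Theorem~\ref{t.main} to fractional moments.

\begin{theorem}\label{t.full}
For every $\zeta\in(0,1]$,
\begin{equation}\label{e.full}
\lim_{N\to\infty}\frac1{\zeta N}\log\E Z_N^\zeta=\lim_{\ep\to0}\ \sup_{\pi}\big\{\Theta(\mu_\pi)+H(\pi)-K^\si(\pi)-(\zeta^{-1}-1)K(\pi)\big\},
\end{equation}
where the supremum is over all $\ep$-plantings.
\end{theorem}

For $\ep\le1$, the quantities $|A|^2=\E|Ax_1|^2$ and $|B|^2=\E|Bx_2|^2$ are bounded independently of $r$. All the profiles $\mu_\pi$ and $L_N(\si)$ thus have bounded second moments, and lie in one compact subset of $\mcl P_1$. By uniform approximation on this set, we may and do assume that $\Theta$ is Lipschitz.

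Both bounds in \eqref{e.full} start from the Gibbs variational principle. Applying it to $\si$ and then to $O$, and using \eqref{e.chain}, we get
\begin{align}
\label{e.gibbs0}
\zeta^{-1}\log\E Z_N^\zeta&=\max\big\{N\E\Theta(L_N(\si))+H(\si\,|\,O)-\zeta^{-1}\KL(O)\big\}\\
\label{e.gibbs}
&=\max\big\{N\E\Theta(L_N(\si))+H(\si)-\KL(O\,|\,\si)-(\zeta^{-1}-1)\KL(O)\big\},
\end{align}
where the maximum is over all joint laws of $(O,\si)$ with $\KL(O)<\infty$.

\begin{proof}[Proof of Theorem~\ref{t.main} and Corollary~\ref{c.main}]
The free energy $F_N$ is a $C$-Lipschitz function of $O$, and it is unchanged if we flip the sign of a row of $O$. By concentration, $F_N-\E F_N\to0$ almost surely and in $L^1$, and
\[
0\le(\zeta N)^{-1}\log\E Z_N^\zeta-\E F_N\le C\zeta .
\]
Hence $F_N$ converges to the limit of \eqref{e.full} as $\zeta\to0$. Let $G(\kappa)$ be the supremum of $\Theta(\mu_\pi)+H(\pi)-K^\si(\pi)$ over the $\kappa$-plantings with $K(\pi)\le\kappa$. For every $\kappa\in(0,1]$, the right side of \eqref{e.full} lies between $G(0+)$ and $\max(G(\kappa),C-(\zeta^{-1}-1)\kappa)$. It therefore tends to $G(0+)$, which equals $\sup(\Theta+s)$ by compactness.

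For the corollary, we take $\Theta=-L\,\msf W_1(\cdot,\mu)$, so that
\[
e^{-NL\de}\mcl N_N(\de)\le Z_N\le\mcl N_N(\de)+e^{N(C-L\de)}.
\]
The function $s$ is upper semicontinuous and bounded above, so $\sup(\Theta+s)$ decreases to $s(\mu)$ as $L\to\infty$. This gives the first claim. It follows that $\mu$ is a limit of profiles of configurations exactly when $s(\mu)>-\infty$, and in that case the plantings $\pi_\ep$ exist by \eqref{e.s}. Conversely, if they exist, then \eqref{e.lower.bis} below gives $\lim F_N\ge\Theta(\mu)=0$ for every $L$, and thus $s(\mu)\ge0$.
\end{proof}

\section{The relative entropy of a planted model}\label{s.planted}

We fix a pair of sources and $\theta\in(0,1)$, and set $m:=\lfloor\theta N\rfloor$. The relation $OX_1=X_2$ requires the Gram matrices of $X_1$ and $X_2$ to be exactly equal. We arrange this by setting aside $m$ rows on each side.

Let $(a_{b,i},x_{b,i})_{i\le N}$ be independent copies of the sources, and let $w_1,\dots,w_N$ be independent standard Gaussian vectors in $\R^r$. Let $\mcl G$ be the event that, for every $j\le N$, the matrices $\sum_{i\le j}x_{b,i}x_{b,i}^\T$ and $\sum_{i\le j}w_iw_i^\T$ are within $N^{2/3}$ of $jI$. By Kolmogorov's inequality, $\P(\mcl G)\to1$. Throughout this section we condition on $\mcl G$.

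For $0\le n\le N-m$, we put $M:=m+n$ and $\Sigma_n:=\sum_{i\le M}w_iw_i^\T$, and define a system $\msf S_n$ as follows. The matrix $X_b\in\R^{M\times r}$ has the $n$ labelled rows $x_{b,1},\dots,x_{b,n}$. Its remaining $m$ rows form the \emph{reservoir}, which is chosen uniformly subject to $X_b^\T X_b=\Sigma_n$. The $M$-by-$M$ orthogonal matrix $O$ is then chosen uniformly subject to $OX_1=X_2$.

\begin{proposition}\label{p.planted}
In the system $\msf S_{N-m}$, with $\mathbf a$ the collection of all the labels, we have
\[
\limsup_{N\to\infty}\frac1N\KL(O\,|\,\mathbf a)\le K .
\]
\end{proposition}

\begin{proof}
Constants may depend on the sources and on $\theta$, and the terms $o(1)$ are uniform in $n$. We begin with two remarks.

First, conditioning on $\mcl G$ multiplies the conditional density of any new variables, given earlier ones, by the factor $\chi:=\P(\mcl G\,|\,\text{earlier, new})/\P(\mcl G\,|\,\text{earlier})$. Integrating against the original conditional law, we have $\int\chi=1$ and $\E\int\chi^2\le1/\P(\mcl G)$. Hence $\chi\to1$ in $L^2$. Moreover, $\chi$ vanishes if a new row has squared norm larger than $CN^{2/3}$.

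Second, if $u$ is a uniform unit vector in $\R^k$ and $G^\T G=\Sigma$, then $G^\T u$ has a density $p_{k,\Sigma}(x)$ proportional to $(1-x\cdot\Sigma^{-1}x)_+^{(k-r-2)/2}$. Let $\gamma$ be the standard Gaussian density. For $m\le k\le N$, $|\Sigma-kI|\le CN^{2/3}$ and $|x|^2\le CN^{2/3}$, we have
\begin{equation}\label{e.density}
\log p_{k,\Sigma}(x)=\log\gamma(x)+o(1)(1+|x|^2).
\end{equation}

\emph{Step 1.} We compare $\msf S_n$ and $\msf S_{n+1}$ by means of two other systems of dimension $M+1$, both with Gram matrix $\Sigma_{n+1}$. The system $\msf R_n$ has $n$ labelled rows and reservoirs $G_1,G_2$ of $m+1$ rows. The \emph{tied} system $\msf T_n$ has $n$ labelled rows, then a row equal to $w:=w_{M+1}$ on both sides, and then reservoirs of $m$ rows.

In each system, we let $Y$ be $\sqrt t\,X_1$ plus a standard Gaussian matrix, where $t\le N^{-1/2}$ will be chosen below. The \emph{observation} $\omega$ consists of the labels, $O$ and $Y$. We denote by $\msf k(\cdot)$ the relative entropy of $\omega$ with respect to the \emph{reference law}, under which the labels are independent with their given laws, $O$ is Haar, and $Y$ is standard Gaussian, all independently. In $\msf S_0$, the matrix $O$ is Haar and independent of $X_1$, so $\msf k(\msf S_0)\le CtN$. Since $\KL(O\,|\,\mathbf a)\le\msf k(\msf S_{N-m})$, it suffices to bound the increments of $\msf k(\msf S_n)$.

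Start from $\msf S_{n+1}$ or $\msf T_n$. On each side, apply an independent Haar rotation $U_b$ to the last $m+1$ rows, and transform $O$ and $Y$ accordingly. The result is $\msf R_n$, and this operation preserves the reference law. Let $u_b$ be the first column of $U_b$. Given $\msf R_n$ and the original $(n+1)$-th rows, the $U_b$ are independent, and uniform subject to $G_b^\T u_b$ being equal to that row. By the chain rule,
\begin{equation}\label{e.dpm}
\msf k(\msf S_{n+1})=\msf k(\msf R_n)+d_n^+,\qquad\msf k(\msf T_n)=\msf k(\msf R_n)+d_n^- .
\end{equation}
Here $d_n^+$ is the expected relative entropy of $(a_{b,n+1},u_b)_{b=1,2}$ given the observation of $\msf R_n$, with respect to independent labels and uniform unit vectors. The quantity $d_n^-$ is defined likewise for $(u_1,u_2)$ in the tied case.

\emph{Step 2.} We show that the tied system is essentially $\msf S_n$. In $\msf T_n$, let $e$ be the basis vector of the tied row, let $v:=O^\T e$, and let $P_v$ be the reflection that exchanges $e$ and $v$. Then $OP_v$ fixes $e$, and we call $\bar O$ its restriction to $e^\perp$. The map $O\mapsto(\bar O,v)$ is a bijection that sends the Haar measure to the product of the Haar and uniform measures.

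We use a bar to denote the removal of the tied row. The constraint $OX_1=X_2$ is equivalent to the two constraints $X_1^\T v=w$ and $\bar O\bar X_1=\bar X_2$. Hence $(\bar X_1,\bar X_2,\bar O,\bar Y)$ is the system $\msf S_n$, and
\begin{equation}\label{e.w}
w=\frac{\bar X_1^\T\bar v}{1-v\cdot e}.
\end{equation}
Integrating out $w$, we see that the density of $v$ given all the variables of $\msf S_n$, with respect to the uniform law, is
\[
\chi\,(1-v\cdot e)^{-r}\,\gamma(w)/p_{M+1,\Sigma_n+ww^\T}(w),
\]
with $w$ as in \eqref{e.w}. Given $X_1$, the variable $1-v\cdot e$ has the law of $(1-w\cdot\Sigma_{n+1}^{-1}w)(1-u')$, where $u'$ is a coordinate of a uniform unit vector in $\R^{M+1-r}$. Together with \eqref{e.density}, this shows that the expected logarithm of the density is $o(1)$. The tied row of $Y$ adds at most $Ct$ to the relative entropy. Thus $\msf k(\msf T_n)\le\msf k(\msf S_n)+o(1)$, and by \eqref{e.dpm},
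\begin{equation}\label{e.increment}
\msf k(\msf S_{n+1})-\msf k(\msf S_n)\le d_n^+-d_n^-+o(1).
\end{equation}
By Pinsker's inequality, up to $o(1)$ in total variation, the observation in $\msf T_n$ is that of $\msf S_n$ together with an independent uniform vector $v$ and independent noise.

\emph{Step 3.} We compute $d_n^+$. Let $\msf C$ be the covariance of all the entries of $X_1$ given $\omega$. In any of our systems, $\partial_t\E\tr\msf C=-\E|\msf C|^2$ and $\tr\msf C\le CN$. By averaging over $t\in[0,N^{-1/2}]$, we can fix $t$ so that, for all but $o(N)$ values of $n$,
\begin{equation}\label{e.good}
\E|\msf C|^2\le N^{7/4}\qquad\text{in both $\msf R_n$ and $\msf S_n$.}
\end{equation}
Let $\la\cdot\ra$ be the conditional expectation given the observation of $\msf R_n$. The density that defines $d_n^+$ is $\la\psi\ra$, where
\[
\psi:=\chi\prod_{b=1}^2\frac{p_b(G_b^\T u_b\,|\,a_{b,n+1})}{p_{m+1,G_b^\T G_b}(G_b^\T u_b)}
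\]
and $p_b(\cdot\,|\,a)$ is the density of $x_b$ given $a_b=a$. By \eqref{e.source} and \eqref{e.density}, we have $\psi\le C\chi$, and $\psi$ is bounded in $L^2$ when the new labels and the $u_b$ have their reference law. In particular, $d_n^+\le C$ for every $n$. Moreover, $\psi$ is within $o(1)$ in $L^1$ of $\prod_b(p_b/\gamma)(G_b^\T u_b\,|\,a_{b,n+1})$.

Assume now that \eqref{e.good} holds, and set
\[
q_b:=\frac{\la G_b\ra^\T\la G_b\ra}{m+N^{3/4}},\qquad y_b:=\la G_b\ra^\T u_b .
\]
The normalization ensures that $q_b\le I$. Let $G_b'$ be an independent copy of $G_b$ under $\la\cdot\ra$. Since $X_2=OX_1$, the bound \eqref{e.good} applies to both sides. It shows that $m^{-1}G_b^\T G_b'$ and $m^{-1}G_b^\T\la G_b\ra$ are $q_b+o(1)$ in $L^2$, while $m^{-1}G_b^\T G_b=I+o(1)$. For a uniform $u_b$, the vectors $y_b$, $G_b^\T u_b-y_b$ and $G_b'^\T u_b-y_b$ are therefore asymptotically independent Gaussians, with covariances $q_b$, $I-q_b$ and $I-q_b$. Expanding the square, we deduce that for bounded Lipschitz functions $\varphi_b$,
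\begin{equation}\label{e.clt}
\Big\la\prod_b\varphi_b(G_b^\T u_b)\Big\ra-\prod_b\int\varphi_b\big(y_b+(I-q_b)^{1/2}g\big)\gamma(g)\,\d g\longrightarrow0\quad\text{in }L^2 .
\end{equation}
This applies to $p_b/\gamma$ and to its products with polynomials, uniformly in the label.

For $0\le q\le I$, consider the channel $y=qx_b+(q-q^2)^{1/2}g$. The density of $y$ given $a_b$, with respect to $\mcl N(0,q)$, is the integral in \eqref{e.clt} for $\varphi_b=p_b/\gamma$ and $q_b=q$. Let $h_b(q)$ be the corresponding expected relative entropy, and let $\msf e_b(q):=\E\Cov(x_b\,|\,a_b,y)\le I-q$. These functions are continuous. If $I-q$ is invertible, then, with $\Ga=q(I-q)^{-1}$,
\begin{equation}\label{e.h}
h_b(q)=\tfrac12\log\det(I+\Ga)-\mcl I_b(\Ga),\qquad\msf e_b(q)=\mcl E_b(\Ga).
\end{equation}
From \eqref{e.clt} and the $L^2$ bound on $\psi$, we obtain that
\begin{equation}\label{e.dplus}
d_n^+=\E[h_1(q_1)+h_2(q_2)]+o(1),
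\end{equation}
and that for every continuous function $\varphi$, with $\omega^+$ the observation of $\msf S_{n+1}$,
\begin{equation}\label{e.newrow}
\E\big[\varphi(q_1,q_2)\Cov(x_{b,n+1}\,|\,\omega^+)\big]=\E\big[\varphi(q_1,q_2)\,\msf e_b(q_b)\big]+o(1).
\end{equation}

\emph{Step 4.} We show that the conditional mean of $X_1$ is nearly the same in all four systems, once they are identified as in Steps 1 and 2. Passing from $\msf R_n$ to $\msf S_{n+1}$ reweights $\la\cdot\ra$ by $\psi$. By the Cauchy--Schwarz inequality, the squared norm of the change in the mean is at most $|\msf C|\la\psi^2\ra/\la\psi\ra^2$. Under the law of $\msf S_{n+1}$, we have $\P(\la\psi\ra\le\kappa)\le\kappa$ and $\E[\la\psi^2\ra/\la\psi\ra]\le C$. If \eqref{e.good} holds, this squared norm is therefore $o(N)$ in probability, and hence in expectation.

Let $\operatorname{err}(\cdot):=N^{-1}\E\tr\msf C$. We have just seen that $\operatorname{err}(\msf R_n)=\operatorname{err}(\msf S_{n+1})+o(1)$ for all but $o(N)$ values of $n$, and Step 2 gives $\operatorname{err}(\msf T_n)=\operatorname{err}(\msf S_n)+o(1)$. By telescoping,
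\[
\sum_n\big(\operatorname{err}(\msf R_n)-\operatorname{err}(\msf T_n)\big)=o(N).
\]
The observation of $\msf T_n$, with the rotations $U_b$, refines that of $\msf R_n$. Each term of the sum is thus the expected squared $\|\cdot\|$-distance between the two conditional means. After discarding $o(N)$ more values of $n$, this distance is $o(1)$. We call the remaining values \emph{good}.

For good $n$, the matrix $\msf E:=M^{-1}\sum_i\Cov((X_1)_i\,|\,\omega)$ is then the same in the four systems, up to $o(1)$ in probability. It is unchanged if $X_1$ is replaced by $X_2$. Likewise, the matrices $q_b$ can be computed from the reservoirs of $\msf S_{n+1}$, up to $o(1)$.

\emph{Step 5.} Take any sequence of good $n$. Along a subsequence, $(q_1,q_2,\msf E)$ converges in law, and $m/M\to\vartheta\ge\theta$. We keep the same notation for the limit, and set $\bar{\msf E}:=\E[\msf E\,|\,q_1,q_2]$. The labelled rows of $\msf S_{n+1}$ are exchangeable, up to $o(1)$ in total variation. Hence \eqref{e.newrow} yields, for $b=1,2$,
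\begin{equation}\label{e.fix1}
\bar{\msf E}=(1-\vartheta)\,\msf e_b(q_b)+\vartheta(I-q_b)\ \ge\ \msf e_b(q_b).
\end{equation}

We turn to the tied system. By \eqref{e.density}, the vector $w$ is asymptotically a standard Gaussian independent of $\msf R_n$. In the limit, we thus have $y_b=q_bw+(q_b-q_b^2)^{1/2}g_b$, with $w,g_1,g_2$ standard Gaussians that are independent of one another and of $q=(q_1,q_2)$. Under the reference law, $y_1$ and $y_2$ have the same marginals, but are independent given $q$. By data processing and lower semicontinuity,
\begin{equation}\label{e.dminus}
\liminf d_n^-\ \ge\ \text{the mutual information between $y_1$ and $y_2$ given $q$.}
\end{equation}
By Step 2 and \eqref{e.w}, the covariance of $w$ given the observation of $\msf T_n$ is, up to $o(1)$, a quadratic form in the independent uniform vector $v$. By \eqref{e.good}, this form concentrates around its mean $\msf E+o(1)$. Since $q$, $y_1$ and $y_2$ are functions of this observation and of the rotations, comparing with estimators of $w$ that are linear in $(y_1,y_2)$ gives
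\begin{equation}\label{e.fix2}
\bar{\msf E}\le\Cov(w\,|\,q,y_1,y_2).
\end{equation}

By \eqref{e.fix1} and \eqref{e.fix2}, we have $\vartheta(I-q_b)\le I-q_{\bar b}$, so $I-q_1$ and $I-q_2$ have the same kernel. If this kernel is nontrivial with positive probability, then $y_1$ and $y_2$ share a coordinate, and $d_n^-\to\infty$. Otherwise, put $\Ga_b:=q_b(I-q_b)^{-1}$. The right side of \eqref{e.fix2} is then $(I+\Ga_1+\Ga_2)^{-1}$, and \eqref{e.fix1} gives $\Ga\le\mathbf T(\Ga)$. The right side of \eqref{e.dminus} is
\[
\tfrac12\E\big[\log\det(I+\Ga_1)+\log\det(I+\Ga_2)-\log\det(I+\Ga_1+\Ga_2)\big].
\]
By \eqref{e.h}, \eqref{e.dplus} and Lemma~\ref{l.crit}, we conclude that $\limsup(d_n^+-d_n^-)\le\E\Phi(\Ga)\le K$. The increments in \eqref{e.increment} are thus at most $K+o(1)$ for good $n$, and at most $C$ for the other $o(N)$ values. Since $K\ge0$, the proposition follows by summation.
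\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t.full}]
Let $\pi$ be an $\ep$-planting with $\ep\le1$, and consider the system $\msf S_{N-m}$ built from its sources. Let $\mathbf a$ collect the sampled species and eigenvalues, but not the sampled spins. The joint law of $(X_1,X_2,O)$ does not depend on which variables are regarded as labels. We can therefore apply Proposition~\ref{p.planted} twice, and get
\[
\KL(O\,|\,\mathbf a)\le NK(\pi)+o(N),\qquad\KL(O\,|\,\mathbf a,\si)\le NK^\si(\pi)+o(N).
\]
With probability tending to one, we can permute the rows on each side, as a function of $\mathbf a$, so that every sampled species equals the prescribed $\ell_i$, and the sampled eigenvalues differ from the prescribed $\lambda_i$ by $o(1)$ on average. We permute $O$ accordingly, and give fixed spins to the reservoir sites. Then $H(\si\,|\,\mathbf a)=(N-m)H(\pi)+o(N)$. By \eqref{e.planting} and the law of large numbers, with probability tending to one,
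\[
\|\si-X_1A^\T\|+\|X_2B^\T-\Lambda X_2A^\T\|\le C(\ep+\sqrt\theta),
\]
where $C$ does not depend on $\pi$. Since $OX_1=X_2$, bounds of the same form hold for $\|J\si-X_1B^\T\|$ and for $\msf W_1(L_N(\si),\mu_\pi)$.

We insert the law of $(O,\si)$ given $\mathbf a$ into \eqref{e.gibbs}, average over $\mathbf a$, and let $N\to\infty$ and then $\theta\to0$. We obtain the expression in braces in \eqref{e.full}, minus $C\ep$, as desired. Using \eqref{e.gibbs0} and $H(\si\,|\,O)\ge0$ instead, we also find that
\begin{equation}\label{e.lower.bis}
\liminf_{N\to\infty}\frac1{\zeta N}\log\E Z_N^\zeta\ge\Theta(\mu_\pi)-\zeta^{-1}K(\pi)-C\ep .\qedhere
\end{equation}
\end{proof}

\section{TAP solutions as certificates}\label{s.tap}

We now construct an event that is typical under a planted law, and that has probability at most $e^{-NK+o(N)}$ under the Haar measure. We fix a pair of sources with finitely many labels, and a maximizer $\Ga$ as in Lemma~\ref{l.crit}. The variable $z_b$ takes values in the range $E_b$ of $\Ga_b$. Since $T_b(\Ga_b)=\Ga_{\bar b}$, the identities \eqref{e.moments} show that $f_b$ takes values in $E_{\bar b}$. Below, all densities, Jacobian matrices and determinants are understood on these subspaces. We put
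\[
\alpha:=\rho^2,\qquad\beta:=\big(\tfrac12(1-\rho^4)\big)^{1/2},\qquad\text{so that }\ \alpha^2+2\beta^2=1 .
\]
Let $W_1,W_2$ be $N$-by-$N$ matrices with independent $\mcl N(0,1/N)$ entries. Let $\Xi_b$ have independent centered Gaussian rows with covariance $\beta^2(\Ga_b+\Ga_b^2)$. These matrices are independent of one another and of $O$. We set
\begin{equation}\label{e.Q}
Q_1:=\alpha O+\beta W_1,\qquad Q_2:=\alpha O^\T+\beta W_2 .
\end{equation}
The matrices $W_b$ will absorb errors in the next section, and the matrices $\Xi_b$ make the iteration below a strict contraction.

We give ourselves $N$ labels on each side, which we omit from the notation. For $Z=(Z_1,Z_2)\in E_1^N\times E_2^N$, we define
\[
\Psi(Z):=\big(Q_2f_2(Z_2)+\Xi_1,\ Q_1f_1(Z_1)+\Xi_2\big).
\]
Let $\mcl T_\tau$ be the set of $Z$ such that, for each $b$, the joint empirical law of the labels and $Z_b$ is within $\msf W_2$-distance $\tau$ of the law of $(a_b,z_b)$. Our certificate is the event
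\[
\mcl A_\tau:=\big\{\text{there exists }Z\in\mcl T_\tau\text{ such that }\|Z-\Psi(Z)\|\le\tau\big\}.
\]

\begin{proposition}[Existence in the planted model]\label{p.exist}
Let $X_1^\circ,X_2^\circ$ be frames whose joint empirical laws with the labels converge in $\msf W_2$ to the laws of $(a_b,x_b^\circ)$, and let $O$ be uniform subject to $OX_1^\circ=X_2^\circ$. Define
\begin{equation}\label{e.iteration}
Z^0_b:=\rho X_b^\circ\Ga_b+\Xi_b+\Xi_b',\qquad Z^{k+1}:=\Psi(Z^k),
\end{equation}
where $\Xi_b'$ has independent centered Gaussian rows with covariance $(1-\beta^2)(\Ga_b+\Ga_b^2)-\rho^2\Ga_b^2$. For every $\tau>0$, there exists $k$ such that, with probability tending to one, $Z^k\in\mcl T_\tau$ and $\|Z^k-Z^{k+1}\|\le\tau$.
\end{proposition}

\begin{proof}
The covariance of $\Xi'_b$ is nonnegative, since $1-\beta^2\ge\rho^2$. We apply Lemma~\ref{l.SE} inductively, using \eqref{e.moments}. The rows of $Z_b^k$ are asymptotically distributed as $z^k_b=\rho\Ga_bx_b^\circ+g_b^k$, where $(g_b^k)_k$ is a centered Gaussian family independent of $(a_b,x_b^\circ)$. Each $z^k_b$ has second moment $\Ga_b+\Ga_b^2$, so $(a_b,x_b^\circ,z_b^k)$ has the law of $(a_b,x_b^\circ,z_b)$. Moreover, the covariance $d_b^k$ of $z_b^{k+1}-z_b^k$ satisfies
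\[
d_{\bar b}^{k+1}=(1-\beta^2)\,\E\big[\big(f_b(z_b^{k+1})-f_b(z_b^k)\big)^{\otimes2}\big].
\]
The pair $(g_b^0,g_b^1)$ is exchangeable, because its cross-covariance is the covariance of $\Xi_b$. If $(g_b^k,g_b^{k+1})$ is exchangeable, then $\E[f_b(z_b^k)f_b(z_b^{k+1})^\T]$ is symmetric, and so $(g_{\bar b}^{k+1},g_{\bar b}^{k+2})$ is exchangeable. Lemma~\ref{l.poincare} thus gives $d^{k+1}\le(1-\beta^2)\mcl M_\Ga d^k$. Since the spectral radius of $\mcl M_\Ga$ is at most $1$, we conclude that $d^k\to0$.
\end{proof}

\begin{proposition}[Rarity under the Haar measure]\label{p.rare}
If $O$ is Haar-distributed, then, uniformly over the labels,
\[
\lim_{\tau\to0}\limsup_{N\to\infty}\frac1N\log\P(\mcl A_\tau)\le-K .
\]
\end{proposition}

\begin{proof}
Fix $\kappa\in(0,1)$. Let $\gamma_\eta$ be the centered Gaussian density with covariance $\eta^2I$ on $E_1^N\times E_2^N$, and consider the smoothed number of solutions
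\[
\mcl V:=\int_{\mcl T_{\tau'}}\gamma_\eta(Z-\Psi(Z))\,\d Z .
\]
We will show that $\mcl V$ is small on average, but not small on the event $\mcl A_\tau$.

\emph{Step 1.} We show that if $\tau'$ is small enough, then $\E\mcl V\le e^{N(\kappa-K)}$ for every $\eta\le1$ and large $N$. Write $\msf h(S):=\frac12\log\det(2\pi eS)$. The logarithm of the density of $z_b$ given $a_b$ is continuous with quadratic growth, and its mean is $-\mcl I_b(\Ga_b)-\msf h(\Ga_b)$. Hence
\[
\frac1N\log\operatorname{vol}(\mcl T_{\tau'})\le\sum_{b}\big(\mcl I_b(\Ga_b)+\msf h(\Ga_b)\big)+o_{\tau'}(1).
\]
For fixed $Z\in\mcl T_{\tau'}$, the expectation of the integrand is the density at $Z$ of the random pair $\Psi(Z)+\eta g$. The law of the first component of this pair is invariant under all orthogonal maps of $\R^N$. Given the first component, the law of the second is invariant under every orthogonal map $U$ that fixes $f_2(Z_2)$. To see this, replace $(O,W_1,W_2)$ by $(UO,UW_1,W_2U^\T)$.

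We apply Lemma~\ref{l.invariant} to these two laws. By \eqref{e.moments}, the relevant Gram matrices are close to $\Ga_1+\Ga_1^2$ and to
\[
\Ga_2+\Ga_2^2-\Ga_2\Ga_1(\Ga_1+\Ga_1^2)^{-1}\Ga_1\Ga_2=\Ga_2+\Ga_2(I+\Ga_1)^{-1}\Ga_2 .
\]
The two values of $\msf h$ add up to $\msf h(\Ga_1)+\msf h(\Ga_2)+\frac12\log\det(I+\Ga_1+\Ga_2)$. Subtracting this from the volume bound leaves $-\Phi(\Ga)=-K$.

\emph{Step 2.} We study the derivative $\mathbf L=\mathbf L(Z)$ of $\Psi$. Fix $L$ so large that the event $\{\max_b\|W_b\|_{\mathrm{op}}>L\}$ has probability at most $e^{-NK}$. From now on we work on its complement, where $\|\mathbf L\|_{\mathrm{op}}\le C$.

Consider any deterministic sequence $Z\in\mcl T_{\tau_N}$ with $\tau_N\to0$, and a standard Gaussian vector $g$. Since $\E\nabla f_b=0$, Lemma~\ref{l.SE} applies to the iteration $g,\mathbf Lg,\mathbf L^2g,\dots$. For $j\ge1$, it shows that the rows of $\mathbf L^jg$ are asymptotically centered, independent of those of $g$, and with covariances at most $(1-\beta^2)^j\mcl M_\Ga^j(I,I)$. Quadratic forms in $g$ concentrate around their traces. There is thus $\varsigma<1$ such that, in probability,
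\begin{equation}\label{e.traces}
N^{-1}\tr\mathbf L^j=o(1),\qquad N^{-1/2}|\mathbf L^j|\le C\varsigma^j+o(1).
\end{equation}
Both quantities are $C_jN^{-1/2}$-Lipschitz functions of $(O,W_1,W_2)$, so their deviations of a fixed size have probability at most $e^{-cN^2}$. They depend on $Z$ only through the $2N$ bounded matrices $\nabla f_b((Z_b)_i)$, and these can be approximated uniformly, to any fixed precision, by a net of size $e^{CN}$. A union bound gives the following. For each $j$ and each prescribed error, if $\tau$ is small enough, then outside an event of probability $e^{-cN^2}$, the estimates \eqref{e.traces} hold with that error for all $Z\in\mcl T_\tau$.

Now set $\mathbf P:=\exp(\sum_{j=1}^k\mathbf L^j/j)$. The function $(1-t)\exp(\sum_{j\le k}t^j/j)$ is entire, and equals $\exp(-\sum_{j>k}t^j/j)$ near the origin. Its Taylor series is therefore $1+\sum_{j>k}c_jt^j$ with $|c_j|\le1$. Choosing $k$ large and then $\tau$ small, we obtain, for all $Z\in\mcl T_\tau$ and outside the exceptional events,
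\begin{equation}\label{e.P}
\det\mathbf P\ge e^{-\kappa N},\qquad|(I-\mathbf L)\mathbf P-I|\le\kappa\sqrt N,\qquad\|\mathbf P\|_{\mathrm{op}}\le C_k .
\end{equation}

\emph{Step 3.} Suppose that $\mcl A_\tau$ is realized by some $Z$, at which \eqref{e.P} holds. In the integral $\mcl V$, we parametrize the variable as $Z'=Z+\eta\mathbf Pg$. If $g$ is a standard Gaussian vector, then the rows of $\mathbf Pg$ have fourth moments bounded by $C_k$. By Taylor's formula, for $g$ in a set of Gaussian measure at least $\frac12$, we have $\|g\|\le C$ and
\[
\|Z'-\Psi(Z')-\eta g\|\le\tau+C\kappa\eta+C_k\eta^2 .
\]
We choose $\eta$ small in terms of $k$, $\kappa$ and $\tau'$, and then $\tau\le\kappa\eta$. For such $g$, we then have $Z'\in\mcl T_{\tau'}$ and $\gamma_\eta(Z'-\Psi(Z'))\ge e^{-C\kappa N}\gamma_\eta(\eta g)$. Hence $\mcl V\ge\frac12e^{-C\kappa N}\det\mathbf P$. By Step 1 and Markov's inequality, $\P(\mcl A_\tau)\le e^{N(C\kappa-K)}$ for large $N$, with $C$ independent of $\kappa$.
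\end{proof}

\section{Every model is nearly planted}\label{s.every}

The upper bound will follow from the next statement, in which no energy function appears.

\begin{theorem}[Approximation by planted models]\label{t.planted}
For each $N$, let $(O,\si)$ have any joint law such that $\KL(O)=O(N)$. Assume that the empirical law of $(\ell_i,\si_i)$ is deterministic and converges. For every $\ep>0$, there are finitely many $\ep$-plantings $\pi_c$, in each of which $(\ell,\si)$ has this limit law, and there is a random index $c$ coupled with $(O,\si)$, such that along a subsequence, $\P(\msf W_1(L_N(\si),\mu_{\pi_c})\le\ep)\to1$ and
\[
\E K(\pi_c)\le\frac1N\KL(O)+\ep,\qquad\E K^\si(\pi_c)\le\frac1N\KL(O\,|\,\si)+\ep .
\]
\end{theorem}

We first make precise the idea of revealing $O$ one vector at a time.

\begin{definition}
Let $\mcl F$ be a $\si$-algebra, and let $X_1$ and $X_2=OX_1$ be $\mcl F$-measurable frames, possibly empty. We call their column spans the \emph{known subspaces} $V_1$ and $V_2$. An \emph{exploration} repeats the following step a fixed number of times. Using the past and fresh randomness, we choose a side $b$ and a unit vector $e\perp V_b$. We observe $u=Oe$ if $b=1$, and $u=O^\T e$ if $b=2$. We then add $e$ to $V_b$ and $u$ to $V_{\bar b}$.

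The \emph{gain} of a step is the expected relative entropy of the law of $u$ given the past, with respect to the uniform law on the unit sphere of $V_{\bar b}^\perp$. The gain of an exploration is the sum of those of its steps. A sequence of triples $(\mcl F,X_1,X_2)$ indexed by $N$ is \emph{$\de$-saturated} if, for every fixed $k$, all explorations of length $k$ have gain at most $(\de+o(1))N$.
\end{definition}

\begin{lemma}[Saturation]\label{l.sat}
Suppose that $\KL(O\,|\,\si)=O(N)$, and let $\de>0$. Along a subsequence, there is a $\de$-saturated triple $(\mcl F,X_1,X_2)$ with a fixed number of columns, such that $\si$ and $J\si$ are $\mcl F$-measurable and have their columns in the span of $X_1$.
\end{lemma}

\begin{proof}
Let $Nv_N(k)$ be the supremum of the gains of the explorations of length $k$ that start from the knowledge of $\si$ and from empty frames. By the chain rule and data processing, $Nv_N(k)\le\KL(O\,|\,\si)$. Along a subsequence, $v_N(k)$ thus converges for every $k$, and the limit $v(k)$ is increasing and bounded. We choose $k$ such that $v(k)\ge\sup v-\de$, and run an exploration of length $k$ with gain $Nv(k)+o(N)$. Any continuation of bounded length then has gain at most $(\de+o(1))N$. This remains true after $2D$ further steps, which we use to reveal $O\si$ and then $O^\T\Lambda O\si$.
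\end{proof}

The next lemma says that a saturated matrix can imitate a planted one. It is essential that the bound depends neither on the number of columns nor on the number of queries.

\begin{lemma}[Sequential coupling]\label{l.coupling}
Let $(\mcl F,X_1,X_2)$ be $\de$-saturated, with a fixed number of columns. Let $X_1^\circ,X_2^\circ$ be $\mcl F$-measurable frames such that $\E\|X_b-X_b^\circ\|^2\le\de+o(1)$. Consider a randomized procedure that knows $\mcl F$ and makes a fixed number of adaptive queries to an orthogonal matrix and its transpose. The queries can be answered in such a way that:
\begin{enumerate}
\item the answers have the same law as for a matrix chosen, given $\mcl F$, uniformly among those that map $X_1^\circ$ to $X_2^\circ$;
\item each answer is a function of $O$, of the past, and of fresh randomness;
\item all the answers are those of one orthogonal matrix $\td O$, and $\E|\td O-O|^2\le24\de+o(1)$.
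\end{enumerate}
\end{lemma}

\begin{proof}
We maintain orthogonal matrices $R_1,R_2$ such that $R_b-I$ has bounded rank, and set $\td O:=R_2OR_1^{-1}$. Initially, we choose $R_b$ so that $R_bX_b=X_b^\circ$ and $|R_b-I|^2\le2\|X_b-X_b^\circ\|^2$. To do so, let $\theta_j$ be the principal angles between the two spans. The orthogonal complements can be matched at a cost of $\sum_j2(1-\cos\theta_j)$, and this is at most $\|X_b-X_b^\circ\|^2$.

The procedure knows $\td O$ on the subspaces $R_bV_b$. By linearity and symmetry, we only need to consider a query $\td O\td e$ with $\td e$ a unit vector orthogonal to $R_1V_1$. We observe $u=OR_1^{-1}\td e$, which is a step of an exploration of $O$. We apply \eqref{e.T2} conditionally on the past, and draw a vector $\td u$ coupled with $u$ and uniform on the unit sphere of $V_2^\perp$. We answer $R_2\td u$. Given the past, this is uniform on the unit sphere of $(R_2V_2)^\perp$, which proves (1) and (2).

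Let $P$ be the rotation in the plane of $u$ and $\td u$ that sends $u$ to $\td u$. We replace $R_2$ by $R_2P$. Since $P$ fixes $V_2$, the new matrix $\td O$ is consistent with all the answers given so far. We have $|R-I|^2=2\tr(I-R)$ for orthogonal $R$. Splitting $I-P$ into its symmetric and antisymmetric parts, we find that
\[
|R_2P-I|^2-|R_2-I|^2=2\tr\big(R_2(I-P)\big)\le2|u-\td u|^2+2\big|(R_2-R_2^\T)\td u\big| .
\]
The last term has expectation $O(N^{-1/2})$, because $R_2-R_2^\T$ has bounded rank and $\td u$ is uniform given the past. By \eqref{e.T2} and saturation, the sum of $\E|u-\td u|^2$ over all the steps is at most $2\de+o(1)$. At the end we thus have $\E|R_b-I|^2\le6\de+o(1)$, and (3) follows.
\end{proof}

\begin{proposition}\label{p.transfer}
In the setting of Lemma~\ref{l.coupling}, let $\mathbf a$ be $\mcl F$-measurable labels for the rows of both sides, with values in a finite set. Consider finitely many pairs of sources with the same $\rho$, indexed by $c$, and let $K_c$ be the corresponding values of \eqref{e.K}. Suppose that there is an $\mcl F$-measurable index $c$ such that the joint empirical laws of the labels and $X_b^\circ$ are within $o(1)$, in $\msf W_2$ and in probability, of the laws of $(a_b,x_b^\circ)$ for the pair $c$. Then, for an absolute constant $C$,
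\[
\E K_c\le\frac1N\KL(O\,|\,\mathbf a)+\frac{C\de}{1-\rho}+o(1).
\]
\end{proposition}

\begin{proof}
Fix $\kappa>0$. By Proposition~\ref{p.rare}, we can choose $\tau$ so that, for each $c$, the event $\mcl A_\tau$ has probability at most $e^{N(\kappa-K_c)}$ when $O$ is Haar. We choose a number of iterations for each $c$ according to Proposition~\ref{p.exist}. We then run the iteration \eqref{e.iteration} for the pair $c$, with independent Gaussian matrices $\td W_b$ in place of $W_b$, and with the queries to the orthogonal matrix answered by Lemma~\ref{l.coupling}. We reveal $\td W_b$ only along the vectors to which it is applied, and for each such vector we query $\td O$ first. By property (1), the iteration produces a point that realizes $\mcl A_\tau$ for the matrices $(\td O,\td W_1,\td W_2,\Xi_1,\Xi_2)$, with probability tending to one.

Let $\Pi_b$ be the orthogonal projection onto the span of the vectors to which $Q_b$ was applied, and define
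\[
W_1:=\td W_1+\frac\alpha\beta(\td O-O)\Pi_1,\qquad W_2:=\td W_2+\frac\alpha\beta(\td O-O)^\T\Pi_2 .
\]
On these vectors, the matrices \eqref{e.Q} built from $(O,W_1,W_2)$ agree with those built from $(\td O,\td W_1,\td W_2)$. The same point therefore realizes $\mcl A_\tau$ for $(O,W_1,W_2,\Xi_1,\Xi_2)$.

We next bound the relative entropy of $(W_1,W_2)$, conditionally on $O$, on $\mcl F$, and on all the randomness other than $(\td W_1,\td W_2)$. We orthonormalize the vectors on side $1$ as they come, and call the result $e_1,e_2,\dots$. By property (2), the shift $\frac\alpha\beta(\td O-O)e_j$ is determined before $\td W_1e_j$ is revealed. Given the past, $W_1e_j$ is thus Gaussian with this mean and with covariance $I/N$. The same holds on side $2$, and the unrevealed parts of the matrices keep their Gaussian law. By the chain rule and property (3), the expected relative entropy of $(W_1,W_2)$ with respect to the Gaussian law is
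\[
\frac{N\alpha^2}{2\beta^2}\,\E\big[|(\td O-O)\Pi_1|^2+|(\td O-O)^\T\Pi_2|^2\big]\le\frac{CN\de}{1-\rho}+o(N).
\]
Given $(\mathbf a,c)$, the expected relative entropy of $(O,W_1,W_2,\Xi_1,\Xi_2)$ with respect to the law in Proposition~\ref{p.rare} is therefore at most $\KL(O\,|\,\mathbf a)+CN\de/(1-\rho)+o(N)$. Here we used \eqref{e.chain} and the fact that $c$ takes a bounded number of values.

On the other hand, the relative entropy of a law $\mathbb Q$ with respect to a law $\P$ is at least $\mathbb Q(\mcl A)\log(1/\P(\mcl A))-\log2$, for every event $\mcl A$. Taking $\mcl A=\mcl A_\tau$ gives the lower bound $N(\E K_c-\kappa-o(1))$. Since $\kappa$ is arbitrary, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.planted}]
It suffices to prove the statement with $C\ep$ in place of $\ep$, where $C$ does not depend on $\ep\in(0,1)$. We set $\rho:=1-\ep^2$, and will choose $\de$ small in terms of $\ep$.

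\emph{Step 1.} We round each $\lambda_i$ to the nearest point of a finite $\ep$-net of $\operatorname{supp}\nu_2$, moving the cell boundaries slightly if they carry mass. For large $N$, this changes $J$ by at most $C\ep$ in operator norm. A planting for the rounded eigenvalues gives one for $\nu_2$: we sample $\lambda$ given its rounded value, independently of $x_2$. This does not change $K$ or $K^\si$, and changes the error in \eqref{e.planting} by at most $C\ep$. We may thus assume that there are finitely many eigenvalues, each with a positive limiting proportion.

By \eqref{e.chain}, we have $\KL(O\,|\,\si)=O(N)$. Lemma~\ref{l.sat} provides a $\de$-saturated triple, with $r$ columns say, and random matrices $A,B$ such that
\begin{equation}\label{e.exact}
\si=X_1A^\T,\qquad J\si=X_1B^\T,\qquad X_2B^\T=\Lambda X_2A^\T .
\end{equation}
The norms $|A|=\|\si\|$ and $|B|=\|J\si\|$ are bounded independently of $r$.

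\emph{Step 2.} The frames may be concentrated on a few rows, so we spread them out. Within each species on side $1$, and within each set of equal eigenvalues on side $2$, we select the $\lfloor\de N\rfloor$ rows of $X_b$ of largest norm. Let $U_b$ act as an independent Haar rotation on each selected set, and as the identity elsewhere. We put
\[
X_b':=U_bX_b,\qquad O':=U_2OU_1^\T,
\]
and add $U_1,U_2$ to $\mcl F$. The triple $(\mcl F,X_1',X_2')$ is $\de$-saturated for $O'$. The rows that were not selected have squared norm at most $2r/\de$, and the others are asymptotically Gaussian. With probability tending to one, the empirical fourth moment of $X'_b$ is therefore bounded independently of $N$.

Given the selected sets, the $U_b$ are independent of $(O,\si)$. For small $\de$, these sets have entropy at most $\ep N$, and so \eqref{e.chain} gives
\begin{equation}\label{e.Oprime}
\KL(O')\le\KL(O)+\ep N,\qquad\KL(O'\,|\,\si)\le\KL(O\,|\,\si)+\ep N .
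\end{equation}
Since $U_2$ commutes with $\Lambda$, the last relation in \eqref{e.exact} holds for $X_2'$. Since $U_1$ moves at most $C\de N$ rows and the spins are bounded,
\begin{equation}\label{e.approx}
\|\si-X_1'A^\T\|+\frac1N\sum_{i=1}^N\big|(J\si-X_1'B^\T)_i\big|\le C\sqrt\de .
\end{equation}

\emph{Step 3.} We use the labels $(\ell_i,\si_i)$ on side $1$, and $\lambda_i$ on side $2$. Consider the laws of pairs $(a,x)$ such that $a$ has the limit law of the labels, $\E[xx^\T]=I$, and $x$ satisfies the fourth-moment bound of Step 2. They form a compact set for the quadratic transport distance restricted to couplings that preserve the label. Those with finite support are dense, up to relaxing the moment bound: round $x$ to a finite set, and apply a linear map close to the identity. We fix a finite $\frac12\sqrt\de$-net made of such finitely supported laws, as well as a finite $\sqrt\de$-net for $(A,B)$. Let $c$ record the elements of these nets that are nearest to the two empirical laws and to $(A,B)$. Along a subsequence, the law of $c$ converges, and we discard the values with vanishing probability.

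We round the rows of $X_b'$ independently, according to an optimal coupling with the law selected by $c$, and then normalize the Gram matrix. We add this randomness to $\mcl F$. We obtain frames $X_b^\circ$ that satisfy $\E\|X_b'-X_b^\circ\|^2\le\de+o(1)$, and whose joint empirical laws with the labels are within $o(1)$ of the selected ones.

Let $\pi_c$ consist of the selected matrices and of the sources \eqref{e.source} built from the selected laws. For any matrix $A$, we have $\E|A(x_b-x_b^\circ)|^2=2(1-\rho)|A|^2$. By \eqref{e.exact} and \eqref{e.approx}, if $\de\le\ep^2$, then each $\pi_c$ is a $C\ep$-planting, and $\msf W_1(L_N(\si),\mu_{\pi_c})\le C\ep$ with probability tending to one.

Finally, we apply Proposition~\ref{p.transfer} to $O'$ twice: once with the labels above, and once with the deterministic labels $\ell_i$ and $\lambda_i$. If $\de\le\ep^3$, then together with \eqref{e.Oprime}, this gives the two inequalities of the theorem.
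\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{t.full}]
We split $Z_N$ according to the empirical law of $(\ell_i,\si_i)$. There are polynomially many terms, and $t\mapsto t^\zeta$ is subadditive. At the price of an error $O(\log N)$, we may thus restrict the maximum in \eqref{e.gibbs} to joint laws under which this empirical law is deterministic. We take a maximizer, for which $\KL(O)=O(N)$ by \eqref{e.gibbs0}. We pass to a subsequence that realizes the upper limit in \eqref{e.full}, and along which the empirical law converges.

We apply Theorem~\ref{t.planted}. Counting the configurations with the given empirical law yields $H(\si)\le NH(\pi_c)+o(N)$ for every $c$. Hence \eqref{e.gibbs} gives
\[
\frac1{\zeta N}\log\E Z_N^\zeta\le\E\big[\Theta(\mu_{\pi_c})+H(\pi_c)-K^\si(\pi_c)-(\zeta^{-1}-1)K(\pi_c)\big]+\frac{C\ep}\zeta+o(1).
\]
The expectation is at most the supremum over all $\ep$-plantings, and we let $\ep\to0$.
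\end{proof}

\section{A Parisi formula for nonlinear interactions?}\label{s.open}

We close with three questions that our argument leaves open.

The first is whether \eqref{e.s} can be reduced to a formula of Parisi type. For a GOE matrix and an energy that is linear in the fields, the value in Theorem~\ref{t.main} must agree with the one that follows from \cite{CHI}, since they are limits of the same sequence. We have no direct proof of this identity. It suggests that near-optimal plantings are built from the magnetizations and cavity fields of the ancestors of $\si$ in the ultrametric tree. For general $\Theta$, one may then guess that $s(\mu)$ is a critical value of an analogue of \eqref{e.Phi} in which $\Ga_1$ and $\Ga_2$ are increasing paths of matrices. We do not know which critical point would be selected.

The second question is quantitative. Lemma~\ref{l.sat} gives no bound on the dimension $r$ that is needed to reach a given precision. Each planting yields a rigorous lower bound on the limit free energy, but we cannot yet tell when a given planting is close to optimal.

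The third is whether the condition $K(\pi)\le\ep$ in \eqref{e.s} can be replaced by $K(\pi)=0$.

\appendix
\section{Gaussian computations}

The first lemma is a form of the state evolution of \cite{Bol,RSF}. In it, $Q_1$ and $Q_2$ are as in \eqref{e.Q}.

\begin{lemma}\label{l.SE}
On each side $b$, fix a data matrix with $N$ rows whose empirical law converges in $\msf W_2$, and which contains a possibly empty frame $X_b^\circ$. Let $O$ be uniform subject to $OX_1^\circ=X_2^\circ$. Repeat the following step finitely many times: apply a function $f$ to the rows of the data and of the earlier outputs on some side $b$, and multiply the result by $Q_b$ to get an output on side $\bar b$. Each $f$ is continuous with linear growth, and has a bounded continuous gradient $\nabla f$ with respect to the outputs.

Define limit variables recursively, by associating with $f$ the output
\[
\alpha\,\E[fx_b^{\circ\T}]\,x_{\bar b}^\circ+\msf G(f).
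\]
Here the $\msf G(f)$ are centered jointly Gaussian vectors, independent of the data, with
\[
\E[\msf G(f)\msf G(f')^\T]=(\alpha^2+\beta^2)\E[ff'^\T]-\alpha^2\E[fx_b^{\circ\T}]\E[x_b^\circ f'^\T].
\]
If $\E\nabla f=0$ at every step, then on each side, the empirical law of the data and outputs converges to the law of the limit variables, in $\msf W_2$ and in probability.
\end{lemma}

\begin{proof}
We treat one column at a time, say on side $1$. By linearity, we may subtract from $f$ its $L^2$ projection onto the coordinates of $x_1^\circ$ and the earlier inputs on that side. This preserves the condition $\E\nabla f=0$. If the remainder vanishes, we drop it; since $Q_1$ has bounded operator norm with high probability, this changes all later vectors by $o(1)$.

Otherwise, let $F\in\R^N$ be the corresponding vector. We claim, by induction, that $OF$ and $W_1F$ are within $o(1)$ in $\|\cdot\|$ of two vectors with independent $\mcl N(0,\E f^2)$ entries, independent of each other and of the past. Indeed, Gaussian integration by parts and $\E\nabla f=0$ show that $f$ is orthogonal to all the Gaussian variables produced so far on side $1$. The subspace on which $O$ is known is spanned by $X_1^\circ$, by the earlier inputs, and by the images under $O^\T$ of the inputs of side $2$. These vectors have an invertible limiting Gram matrix, and $F$ is asymptotically orthogonal to each of them. The matrix $W_1$ is known only on the earlier inputs. Given the past, $O$ is uniform and $W_1$ is Gaussian on the respective orthogonal complements. The claim follows, and the lemma is then a consequence of the law of large numbers.
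\end{proof}

\begin{lemma}\label{l.poincare}
Let $(g,g')$ be an exchangeable pair of jointly Gaussian vectors, and let $d$ be the covariance of $g-g'$. For every Lipschitz function $\varphi$,
\[
\E\big[(\varphi(g)-\varphi(g'))^2\big]\le\E\big[\nabla\varphi(g)\cdot d\,\nabla\varphi(g)\big].
\]
\end{lemma}

\begin{proof}
The cross-covariance is symmetric. After an affine change of variables, we may thus assume that $g$ is standard, and that the cross-covariance is diagonal with entries $c_i\in[-1,1]$. Both sides are then diagonal in the Hermite basis. For the multi-index $(n_i)$, their eigenvalues are $2(1-\prod_ic_i^{n_i})$ and $2\sum_in_i(1-c_i)$. We conclude with the inequality $1-cc'\le(1-c)+(1-c')$, valid for $c,c'\le1$.
\end{proof}

\begin{lemma}\label{l.invariant}
Let $V\subset\R^N$ be a subspace of bounded dimension. Let $\msf M\in\R^{N\times d}$ be a random matrix whose law is invariant under the orthogonal maps that fix $V$ pointwise. Let $\Xi$ be independent of $\msf M$, with independent centered Gaussian rows whose common covariance lies between $C^{-1}I$ and $CI$. The density of $\msf M+\Xi$ at $Z$ is at most
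\[
\exp\Big(-\frac N2\log\det(2\pi eS)+o(N)\Big),\qquad\text{where }\ S:=\frac1NZ^\T\Pi_{V^\perp}Z,
\]
uniformly over the law of $\msf M$ and over $Z$ such that $\|Z\|\le C$ and $S\ge C^{-1}I$.
\end{lemma}

\begin{proof}
Let $p$ be the density of $\Xi$. By invariance, it suffices to bound the average of $p(\cdot-\msf M)$ over the orbit of $Z$, for each fixed $\msf M$. If $\|\msf M\|$ exceeds a large constant, the bound is immediate. Otherwise, $\log p(\cdot-\msf M)$ varies by $o(N)$ over $\|\cdot\|$-distances of order $N^{-1/4}$ from the orbit.

Consider the shell of matrices $Z'$ such that $\|\Pi_V(Z'-Z)\|\le N^{-1/4}$ and $|S'-S|\le N^{-1/4}$, where $S'$ is defined from $Z'$ as $S$ is from $Z$. It is a union of orbits, each within $CN^{-1/4}$ of that of $Z$. The average over the orbit is thus at most $e^{o(N)}$ times the average over the shell, and the latter is at most the inverse of the volume of the shell. A Gaussian matrix with row covariance $S$ satisfies the second constraint with probability tending to one. This volume is therefore at least $\exp(\frac N2\log\det(2\pi eS)-o(N))$.
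\end{proof}

\end{document}
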